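# The mixing time of random reversible circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random reversible circuit on $n$ wires is a sequence of independent gates, each of which picks three wires and adds a random Boolean function of two of them to the third. How many gates are needed before the images of any $k$ distinct strings are close to uniform? Counting shows that order $nk/\log n$ gates are necessary. We prove that this many also suffice whenever $(\log n)^C\le k\le 2^{n^c}$, where $c$ and $C$ are universal constants. The best earlier upper bound was $nk\,\mathrm{polylog}(nk)$.

## 1 Introduction

A reversible circuit shuffles a deck of $2^n$ cards, namely the strings in $\{0,1\}^n$. If any $k$ cards end up in nearly uniform positions, the circuit is called almost $k$-wise independent. Gowers [7] began the study of how many random three-bit gates this takes. A gate is described by $O(\log n)$ bits, and the positions of $k$ cards by about $nk$ bits. So order $nk/\log n$ gates are needed. We show that this is the true order for a wide range of $k$, including every power of $n$ (Theorem 8).

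The method comes from Morris's analysis of the Thorp shuffle [13]. He splits the relative entropy among positions by the chain rule. At each position he reveals everything but one coin, compares the two outcomes of that coin, and discards the rest by projection. The estimate is local, so the same random shuffle serves for all positions. We do this with wires as the positions. In our setting the reuse of randomness means that a short random circuit can certify far more entropy gain than it costs to reveal. This gives a gain of order $\log n$ bits per gate.

## 2 Previous work

Gowers [7] proved that $\mathrm{poly}(n,k)$ gates suffice. For the gates considered here, Hoory, Magen, Myers and Rackoff [10] obtained $n^3k^3$ and Brodsky and Hoory [4] obtained $n^2k^2$, up to logarithmic factors. He and O'Donnell [9] and Chen, Haah, Haferkamp, Liu, Metger and Tan [5] improved the spectral gap. The latter paper shows that $O(n^4k)$ gates suffice for every $k$, and that $n^2k\,\mathrm{polylog}(nk)$ suffice for $k\le 2^{c'n}$. Gretta, He and Pelecanos [8] used log-Sobolev inequalities to get $nk\,\mathrm{polylog}(nk)$ for $k\le 2^{n/50}$. To our knowledge this was the best bound in total variation. For the linear analogue, in which a gate adds one wire to another, see Ben-Hamou [2] and Pillai and Smith [14].

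Our proof is self-contained apart from standard facts, but it borrows several ideas.

- Comparison with a chain that resamples a whole wire, on suitably generic states, appears in [4, 8, 9] and [2, 14]. Lemma 5(b) is a weak form of the theorem of [8], which we prove again for completeness.
- Building products from commutators is classical (see [3] and [12]).
- Proposition 1(c) is an inequality of Kaimanovich–Vershik type [11].
- We also use Shannon's random coding argument (see [6]) and a simple case of the correlation gap [1].

## 3 Background

Logarithms are to base 2, and bits are added mod 2. A *gate* $(a,p,q,\varphi)$ replaces $x_a$ by $x_a+\varphi(x_p,x_q)$. Here $a,p,q\in[n]$ are distinct *wires* and $\varphi$ is one of the 16 Boolean functions of two bits.

A *state* is a $k$-tuple of *cards*, that is, an element of $\Omega=(\{0,1\}^n)^k$. A permutation of $\{0,1\}^n$ acts on a state card by card. Let $\xi_1,\xi_2,\dots$ be independent uniform gates and put $X_t=\xi_t\cdots\xi_1X_0$. Let $\Omega'$ be the set of states with distinct cards and $\mathcal U'$ the uniform distribution on it. Define
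$$T_{\rm mix}=\min\{t:\ \|\mathcal L(X_t)-\mathcal U'\|_{\rm TV}\le 1/4\text{ for all }X_0\in\Omega'\}.$$

Write $H$ for entropy, $I$ for mutual information, and $\mathrm{ENT}(X)=nk-H(X)$. Pinsker's inequality gives
$$\|\mathcal L(X)-\mathcal U'\|_{\rm TV}\le\sqrt{\mathrm{ENT}(X)}+k^22^{-n}.\tag{1}$$
Let $X^A$ be the restriction of all cards to the wires in $A$, and put $\mathrm{ENT}(X^A)=|A|k-H(X^A)$. Everything below applies to such restricted states as well. We write $X_S$ for $X$ conditioned to lie in a set $S$.

If $Z$ is a random permutation of $\Omega$ independent of $X$, its *gain* is
$$\Delta(Z;X)=H(ZX)-H(X).$$
Put $h_t=H(X_{t+1})-H(X_t)$.

**Proposition 1.** *Let $X,Z,Z'$ be independent.*

(a) *$\Delta(Z;X)=I(Z;ZX)\ge0$, and $\Delta(ZZ';X)=\Delta(Z';X)+\Delta(Z;Z'X)$.*

(b) *$\Delta(Z;X)$ is concave in the law of $Z$.*

(c) *If $Z$ and $Z'$ always commute, then $\Delta(Z;Z'X)\le\Delta(Z;X)$.*

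(d) *If $Z$ reads and alters only wires in $A$, then $\Delta(Z;X)\ge\Delta(Z;X^A)$.*

(e) *$\Delta(Z;X)\ge \mathbf P(X\in S)\,\Delta(Z;X_S)-1$.*

**Proof.** For (a), note that $H(ZX\mid Z)=H(X)$. Part (b) is concavity of $H$. Parts (c) and (d) follow from (a) and data processing. For (e), reveal whether $X\in S$. This does not increase $H(ZX)$, and it lowers $H(X)$ by at most 1. ∎

Let $K$ be a finite group acting on states. We write $\Delta(K;X)$ for the gain of a uniform element of $K$. It is monotone in $K$. By (c), it is submodular, and hence subadditive, on groups that commute with each other elementwise.

Let $f$ be the probability mass function of $X$, and let $f_K$ be its average over $K$. Define
$$\delta_K(x)=\log\frac{f(x)}{f_K(x)},\qquad d(K;X)=\sum_x\Big(\sqrt{f(x)}-\sqrt{f_K(x)}\Big)^2 .$$
Then $\delta_K\le\log|K|$ and $\Delta(K;X)=\mathbf E\,\delta_K(X)$.

Call a random variable $\zeta$ *tame* if $\mathbf E\,2^\zeta\le1$. A tame variable satisfies $\mathbf P(\zeta>u)\le2^{-u}$. By convexity, an average of tame variables is tame.

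**Proposition 2.** *The following variables are tame:*

(a) *$\delta_{K'}(X)-\delta_K(X)$, if $K'\subset K$;*

(b) *$\delta_{K_1K_2}(X)-\delta_{K_1}(X)-\delta_{K_2}(X)$, if $K_1$ and $K_2$ commute;*

(c) *$\delta_K(X)-\delta'_K(ZX)-\log N$, if $Z$ is drawn independently and uniformly from a list of $N$ permutations that commute with $K$, and $\delta'$ is defined from the law of $ZX$.*

*Moreover, for every set $S$,*
$$\Delta(K;X_S)\le \mathbf E\big(\delta_K(X)\mid X\in S\big)+\log\big(1/\mathbf P(X\in S)\big).\tag{2}$$

**Proof.** In (a), $\mathbf E2^\zeta=\sum ff_K/f_{K'}$. Averaging over $K'$ shows that this is at most $\sum f_K=1$.

In (b), $\mathbf E2^\zeta\le\sum f_{K_1}f_{K_2}/f_{K_1K_2}$. Averaging over $K_1$ shows that this is at most 1.

In (c), let $f'$ be the mass function of $ZX$. Then $f'(ZX)\ge f(X)/N$, so $2^\zeta\le f'_K(ZX)/f_K(X)$. For fixed $z$ the function $f_K'(z\,\cdot)$ is $K$-invariant, so $\sum_x f(x)f'_K(zx)/f_K(x)\le1$.

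Finally, conditioning on $S$ adds $\log(1/\mathbf P(S\mid\text{orbit}))$ to $\delta_K$. Since $\mathbf E\big(1/\mathbf P(S\mid \text{orbit})\,\big|\,S\big)\le1/\mathbf P(S)$, Jensen's inequality gives (2). ∎

**Lemma 3.** *Let $\psi=\sqrt f$, and let $P_K$ denote averaging over $K$. Then*
$$\|\psi-P_K\psi\|_2^2\le d(K;X)\le\min\big\{2\|\psi-P_K\psi\|_2^2,\ \Delta(K;X)\big\},$$
*and for $u\ge1$,*
$$(u-2)\,\mathbf P(\delta_K(X)\ge u)\le\Delta(K;X)\le4u\,d(K;X)+\mathbf E\big(\delta_K(X);\ \delta_K(X)>u\big).$$

**Proof.** Consider an orbit on which $\psi$ has mean $\mu$ and root mean square $\nu$. Its contributions per point to $\|\psi-P_K\psi\|^2$ and to $d$ are $(\nu-\mu)(\nu+\mu)$ and $2\nu(\nu-\mu)$. This compares those two quantities.

For the rest, write $\Delta\ln2=\sum\big(f\ln(f/f_K)-f+f_K\big)$. Calculus gives
$$(\sqrt a-\sqrt b)^2\le a\ln(a/b)-a+b\le\big(2+\ln^+(a/b)\big)(\sqrt a-\sqrt b)^2 .$$
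Now split the sum according to the size of $\delta_K$. ∎

**Lemma 4.** *Let $K_1,\dots,K_j$ be subgroups of $K$. Suppose that the product $\eta_j\cdots\eta_1$ of independent uniform elements $\eta_i\in K_i$ takes each value with probability at most $2/|K|$. Then $\Delta(K;X)\le1+\sum_i\Delta(K_i;X)$.*

**Proof.** Let $Y_0=X$. Draw $Y_i$ from the law of $X$ conditioned to lie in the $K_i$-orbit of $Y_{i-1}$. Each $Y_i$ has the law of $X$.

Compare this path with the one in which each $Y_i$ is uniform on the same orbit. Given $Y_0$, the mean relative entropy between the two paths is $\sum_i\Delta(K_i;X)$. The law of the endpoint of the second path is at most twice the uniform law on the $K$-orbit $O$ of $Y_0$. By data processing,
$$\mathbf E\log|O|-H(Y_j\mid Y_0)\le1+\sum_i\Delta(K_i;X).$$
The left side is at least $\mathbf E\log|O|-H(Y_j\mid O)=\Delta(K;X)$. ∎

We need some notation for particular groups. Let $N_a$ flip wire $a$. Suppose $\tau$ is an involution of $\{0,1\}^n$ that involves only a set $C$ of wires.

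- If $F$ is a Boolean function of the wires outside $C$, then $\tau\otimes F$ applies $\tau$ to those cards $x$ with $F(x)=1$. For a linear space $V$ of such functions, $\tau\otimes V$ is an abelian group.
- $R(\tau)$ is the group that applies $\tau$ to an arbitrary subset of the $k$ cards.

Put $R_a=R(N_a)$ and $R_B=\prod_{a\in B}R_a$. A uniform element of $R_a$ resamples wire $a$ on every card. Let $\beta(X)=\frac1n\sum_a d(R_a;X)$. By subadditivity and Lemma 3 with $u=k$,
$$\mathrm{ENT}(X)\le\sum_a\Delta(R_a;X)\le4nk\,\beta(X).\tag{3}$$

## 4 Random reversible circuits

Throughout, $n$ is large and $2\le k\le2^{n^c}$ with $c=10^{-9}$. We have not tried to optimize constants. The letter $C$ denotes universal constants, and $o(1)$ is uniform in $k$. Put
$$\lambda=\lceil\log(nk)\rceil,\qquad\alpha=\lambda^{-28},\qquad t_0=\lceil nk/\lambda^2\rceil .$$
Note that $\lambda^{10^8}\le n$. Let $\mathrm{sep}_r(X)$ be the probability that some two cards of $X$ agree on an independent uniform set of $100r$ wires.

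The proof rests on three lemmas. The first is a crude bound.

**Lemma 5.** *Let $X_0\in\Omega'$ and let $r$ be an integer with $10\lambda\le r\le n/1000$.*

(a) *If $t\ge Cnr^2$, then $\mathrm{sep}_r(X_t)\le k^22^{-r}$.*

(b) *If $t\ge Cnk'r^6$, then any $k'$ of the cards have relative entropy at most $2^{-r/2}$ at time $t$.*

The second is the main estimate. It says that each gate adds order $\log n$ bits for as long as the state is confined to a small set.

**Lemma 6.** *Suppose $k\ge\lambda^{10^8}$. There is an $\ell\le n\lambda$ with the following property. If $X_0\in\Omega'$, $t\ge t_0$, and $\mathbf P(X_t\in S)\ge1/10$ for some set $S$ with $|S|\le2^{(1-\alpha)nk}$, then $h_{t+\ell}\ge(\log n)/2000$.*

The third disposes of the entropy that remains.

**Lemma 7.** *Suppose $k\ge\lambda^{10^8}$. Let $X_0$ be random, with mass function at most $2^{(2\alpha-1)nk}$, and suppose $\mathrm{sep}_{20\lambda}(X_t)\le(nk)^{-16}$ for all $t$. Then $\mathrm{ENT}(X_t)\le2/(nk)$ for $t\ge3nk/\lambda^2$.*

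We first deduce the theorem from these lemmas.

**Theorem 8.** *There is a universal constant $C$ such that for all large $n$ and all $2\le k\le2^{n^c}$,*
$$\frac{nk-2}{3\log n+4}\le T_{\rm mix}\le C\Big(\frac{nk}{\log n}+n\log^Cn\Big).$$
*In particular, $T_{\rm mix}=\Theta(nk/\log n)$ for $(\log n)^{C+1}\le k\le2^{n^c}$.*

**Proof.** At most $(16n^3)^t$ states are possible at time $t$, and $|\Omega'|\ge2^{nk-1}$. This gives the lower bound.

If $k<\lambda^{10^8}$, then $\lambda\le2\log n$. The upper bound then follows from (1) and Lemma 5(b) with $r=10\lambda$.

Otherwise, let $S_t$ be the set of states that have probability at least $2^{(\alpha-1)nk}$ at time $t$. Then $|S_t|\le2^{(1-\alpha)nk}$. Since $\sum_th_t\le nk$, Lemma 6 shows that $\mathbf P(X_t\in S_t)<1/10$ for some $t$ between $t_0$ and $t_0+2001\,nk/\log n$.

Condition on $X_t\notin S_t$. This increases probabilities by a factor of at most $10/9$. So by Lemma 5(a), the chain restarted from the conditioned law satisfies the hypotheses of Lemma 7. After $\lceil 3nk/\lambda^2\rceil$ more steps, (1) shows that the original chain is within $1/10+o(1)$ of $\mathcal U'$. ∎

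### 4.1 Proof of Lemma 5

We first show that for any random state $X_t$ and any $r\le n/1000$,
$$\beta(X_t)\le2(200r)^5h_t+2\,\mathrm{sep}_r(X_t).\tag{4}$$

Let $\psi$ be the square root of the mass function of $X_t$. For $a\notin W$, let $K(a,W)$ be the group that adds an arbitrary function of $x_W$ to $x_a$. Let $b(i)$ be the mean of $\|\psi-P_{K(a,W)}\psi\|^2$ over uniform $a$ and $W$ with $|W|=i$. A random gate is a uniform element of a random $K(a,W)$ with $|W|=2$. So $b(2)\le h_t$, by Lemma 3 and Proposition 1(b).

Suppose $|W|=2^j+1$. Split $W$ into $W_1$ and $W_2$, of sizes $2^{j-1}$ and $2^{j-1}+1$, and choose a further wire $p$ at random. Let $u$ add $x_pF_1(x_{W_1})$ to $x_a$, and let $v$ add $F_2(x_{W_2})$ to $x_p$, where $F_1,F_2$ are uniform. Then $uvuv$ adds $F_1F_2$ to $x_a$.

A nontrivial character of $K(a,W)$ gives a nonzero bilinear form in $(F_1,F_2)$, so its mean at $uvuv$ is at most $1/2$. Hence
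$$\|\psi-P_{K(a,W)}\psi\|^2\le\mathbf E\|\psi-uvuv\,\psi\|^2\le8\,\mathbf E\|\psi-u\psi\|^2+8\,\mathbf E\|\psi-v\psi\|^2 .$$
For a uniform element $\eta$ of a group $K$ we have $\mathbf E\|\psi-\eta\psi\|^2=2\|\psi-P_K\psi\|^2$. Here $u$ is uniform in a subgroup of $K(a,W_1\cup\{p\})$ and $v$ is uniform in $K(p,W_2)$. Therefore $b(2^j+1)\le32\,b(2^{j-1}+1)$, and so $b(2^j+1)\le2^{5j}h_t$.

Take $100r\le2^j<200r$. The set of states whose cards are distinct on $W$ is invariant under $R_a$. On this set, $K(a,W)$ and $R_a$ have the same orbits. Together with Lemma 3, this proves (4).

*Part (a).* The Hamming distance $i$ between two given cards increases by one with probability at least $i(n-i)/(2n^2)$. It decreases by one with probability at most $i^2/n^2$, and it never reaches 0. The expected change in $V(i)=1/\binom{i+r}{r}$ is therefore at most
$$V(i)\,\frac{ri}{n^2}\Big(1-\frac{n-i}{2(i+r+1)}\Big).$$
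This is at most $-V(i)/(12n)$ for $i\le n/10$, and it is always at most $V(i)r/n$. Hence at time $t$,
$$\mathbf EV\le e^{-t/12n}+12(r+1)V(\lceil n/10\rceil).$$
By Markov's inequality, the distance is at most $n/100$ with probability at most
$$n^re^{-t/12n}+12(r+1)5^{-r}\le2^{-r-1}.$$
Otherwise the two cards agree on $100r$ random wires with probability at most $e^{-r}$. Now sum over pairs of cards.

*Part (b).* Apply (3), (4) and part (a) to the chain of $k'$ cards. After time $Cnr^2$, the excess of the relative entropy over $8nk^32^{-r}$ shrinks by a factor $1-1/(8nk'(200r)^5)$ at each step. It is at most $nk$ to begin with, and the claim follows. ∎

### 4.2 Cones

From now on $k\ge\lambda^{10^8}$. Let $w$ be either $\lambda^{67}$ (for Lemma 6) or $\lambda^{18}$ (for Lemma 7). Put
$$\ell=n+\lceil480\,n\ln w\rceil,\qquad\Lambda=w^{12000},\qquad m=\lfloor n/\Lambda^2\rfloor,\qquad g=\xi_\ell\cdots\xi_1 .$$
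Independently of $g$, choose an ordered list of distinct wires uniformly at random. We call them *roots*. The first $m$ are *targets*, and at most $m$ further ones are *sources*.

For a root $r$, let $C_\ell=\{r\}$. If $\xi_t$ touches $C_t$, form $C_{t-1}$ by adding the wires of $\xi_t$. Otherwise put $C_{t-1}=C_t$. The gates that touch in this way form the *cone* of $r$, and we write $C(r)=C_0$. The involution and the function
$$\tau_r=g^{-1}N_rg,\qquad v_r(x)=(gx)_r$$
are determined by the cone and involve only wires in $C(r)$. A root is *free* if $C(r)$ is disjoint from $C(r')$ for every other root $r'$.

**Lemma 9.** *Fix a position in the list of roots, and let $r$ be the root there. With probability $1-o(1)$, $r$ is free, $|C(r)|\le\Lambda$, the cones together cover at most $n/\Lambda$ wires, and the cone of $r$ contains $w$ distinguished gates $(a_i,p_i,q_i,\varphi_i)$ on disjoint triples, called leaves, such that:*

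- *If $r$ is a source, then $v_r=v^0+\sum_{i\le w}\varphi_i(x_{p_i},x_{q_i})$, where $v^0$ does not depend on the $\varphi_i$.*
- *If $r$ is a target, then $\tau_r=\tau^0\prod_{i\le w}N_{a_i}^{z_i}$, where $z_i$ is the coefficient of $x_{p_i}$ in the polynomial $\varphi_i$. Here $\tau^0$ does not depend on the $z_i$, and it commutes with each $N_{a_i}$.*

*This event and the choice of leaves do not depend on the functions of $\xi_1,\dots,\xi_n$, and they respect relabeling of the wires.*

**Proof.** A gate touches $C_t$ with probability at most $3|C_t|/n$, and it then adds at most two wires. So
$$\mathbf E|C(r)|^2\le(1+24/n)^\ell\le\Lambda .$$
Markov's inequality gives the two size bounds.

For a fixed wire $a$, the set of wires whose cones contain $a$ is built by the same rule run forward in time. It therefore obeys the same moment bound. Hence two given roots have intersecting cones with probability at most $\Lambda/(n-1)$, and $r$ is free with probability $1-O(1/\Lambda)$.

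The probability that some $\xi_t$ has two wires in $C_t$ is at most $3\ell\Lambda/n^2=o(1)$. We exclude this event.

Define sets $\Phi_t\subset C_t$ for $\ell\ge t\ge n$, starting from $\Phi_\ell=\{r\}$. Suppose $\xi_t=(a,p,q,\varphi)$ has $\varphi=x_p$.

- For a source, add $p$ if $a\in\Phi_t$ and $p,q\notin C_t$.
- For a target, add $a$ if $p\in\Phi_t$ and $a,q\notin C_t$.

In all other cases put $\Phi_{t-1}=\Phi_t$. Let $g_t=\xi_\ell\cdots\xi_{t+1}$. Since no gate has two wires in $C_t$, backward induction gives the following. For a source, flipping any wire of $\Phi_t$ always flips $(g_tx)_r$. For a target, $g_t^{-1}N_rg_t$ always flips every wire of $\Phi_t$.

While $|C_t|\le n/2$, the set $\Phi_t$ grows with probability at least $|\Phi_t|/(80n)$. So the mean of $1/|\Phi_t|$ on that event falls by a factor $1-1/(160n)$ at each step, and at $t=n$ it is at most $w^{-3}$. Thus $|\Phi_n|\ge w^2$ with probability $1-o(1)$.

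Call one of $\xi_1,\dots,\xi_n$ *isolated* if it shares no wire with the others. Each is isolated with probability at least $e^{-10}$. By the bounded differences inequality, at least $n/10^5$ are isolated with probability $1-o(1)$. Their wires are uniformly placed, independently of $\Phi_n$. So by Chebyshev's inequality, with probability $1-o(1)$ at least $w$ isolated gates have $a\in\Phi_n$ (for a source) or $p\in\Phi_n$ (for a target). Let the first $w$ of them be the leaves. Their other wires lie outside $C_n$.

For a source, a leaf adds $\varphi_i$ to a wire whose flip always flips the output. For a target, conjugation by a leaf multiplies the involution by the map that adds
$$\varphi_i(x_{p_i},x_{q_i})+\varphi_i(x_{p_i}+1,x_{q_i})=z_i+z_i'x_{q_i}$$
to $x_{a_i}$, where $z_i'$ is the quadratic coefficient of $\varphi_i$. The other gates among $\xi_1,\dots,\xi_n$ do not touch the leaves. Both formulas follow. ∎

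Thus, given the event in Lemma 9, the functions at the leaves are independent and uniform, and they affect no other cone.

We will use two inequalities. Let $Z=\prod_bZ_b$ be a product over the targets of commuting random permutations. The factors are independent given the roots, and they are independent of the gates and of $X_0$. Since $H(ZgX_0\mid g,\text{roots})\le H(ZX_\ell\mid\text{roots})$,
$$\mathbf E\,\Delta(g^{-1}Zg;X_0)\le H(X_\ell)-H(X_0)+\mathbf E\,\Delta(Z;X_\ell).\tag{5}$$
On the left the gain is computed with $g$ and the roots fixed. On the right it is computed with the roots fixed.

For a target $b$, let $A_b$ be the set of wires outside the cones of the free targets that precede $b$. Suppose that whenever $b$ is free, $g^{-1}Z_bg$ alters only wires in $C(b)$ and reads only wires in $A_b$. Discard the factors of targets that are not free. Then apply the chain rule and projection, Proposition 1(a) and (d). For any random state $X$ this gives
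$$\Delta(g^{-1}Zg;X)\ge\sum_{b\text{ free}}\Delta\big(g^{-1}Z_bg;\,X^{A_b}\big).\tag{6}$$

### 4.3 Quadratic terms

In this subsection and the next, $w=\lambda^{67}$. Put
$$s=\Lambda^4,\qquad\theta=\lambda^{-32},\qquad w_0=\lceil\log(8k/s)\rceil\le\lambda .$$
Let $W$ and $J$ be disjoint sets of $w_0$ and $s$ wires. Call a state *$(W,J)$-generic* if cards that agree on $W$ have linearly independent restrictions to $J$.

**Lemma 10.** *If $X_0\in\Omega'$ and $t\ge t_0$, then $X_t$ fails to be $(W,J)$-generic with probability at most $2^{-s/3}$.*

**Proof.** Failure requires a nonempty set of at most $s+1$ cards that agree on $W$ and sum to zero on $J$. For a uniform state, the expected number of such sets is at most
$$\sum_{j\ge1}\binom kj2^{-w_0(j-1)-s}\le2^{w_0-s}e^{s/8}\le2^{-s/2}.$$
Apply Lemma 5(b) with $k'\le s+1$ and $r=10\lambda s$, which is allowed because $t_0\ge Cn(s+1)r^6$. By Pinsker's inequality, the probability for each set differs from its uniform value by at most $2^{-r/4}$. There are at most $2^{\lambda(s+1)}$ sets. ∎

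To form a *pool of size $j$* in a set $U$ of wires, choose $j$ independent uniform pairs of distinct wires of $U$. The pool is the linear span of all Boolean functions of any one of these pairs. Its dimension is at most $4j$.

The next lemma shows that a state far from uniform can be detected with quadratic functions alone.

**Lemma 11.** *Let $Y$ be a random state on a set $A$ of at least $n/2$ wires, with $\mathrm{ENT}(Y)\ge\alpha nk/2$. Suppose that for all $W,J\subset A$ as above, $Y$ fails to be $(W,J)$-generic with probability at most $2^{-s/4}$. Let $a$ be uniform in $A$, and let $V$ be a pool of size $s$ in $A\setminus\{a\}$. Then*
$$\mathbf E\,\Delta(N_a\otimes V;Y)\ge5\theta s .$$

**Proof.** All gains are taken at $Y$. For disjoint $B,J,W\subset A$, let $G(B,J,W)$ be the abelian group of maps $x_B\mapsto x_B+u(x_W)\,x_J$, where $u$ is any matrix-valued function. Define
$$z(i)=2^{-i}\,\mathbf E\,\Delta(G(B,J,W)),$$
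where $B,J,W$ are uniform disjoint sets of sizes $s,s,i$.

By submodularity, $\mathbf E\Delta(R_B)\ge(s/|A|)\,\mathrm{ENT}(Y)\ge\alpha sk/2$. When $|W|=w_0$, the set of generic states is invariant under $R_B$. On this set $G(B,J,W)$ and $R_B$ have the same orbits, so their gains differ by at most $sk2^{-s/4}\le1$. Since $2^{w_0}\le16k/s$, we get
$$z(w_0)\ge\alpha s^2/40.\tag{7}$$

Now let $i\ge2$. Split $W$ into $W_1$ and $W_2$, of sizes $\lfloor i/2\rfloor$ and $\lceil i/2\rceil$, and put $m_1=2^{|W_1|}$ and $m_2=2^{|W_2|}$. Choose a further set $B'$ of $s$ wires. Let $K$ be the group of maps that act on $(x_B,x_{B'},x_J)$ by block matrices
$$\begin{pmatrix}1&u(x_{W_1})&y(x_W)\\0&1&v(x_{W_2})\\0&0&1\end{pmatrix}.$$
It contains $U_1=G(B,B',W_1)$, $U_2=G(B',J,W_2)$ and $G(B,J,W)$.

Consider a product $u_1v_1\cdots u_ju_j'$ of independent uniform elements taken alternately from $U_1$ and $U_2$, with $u_j'=v_j$ and $j=m_1+m_2+2$. Let $\bar u_e=u_1+\dots+u_e$ and $\bar v=v_1+\dots+v_j$. The off-diagonal blocks of the product are $\bar u_j$, $\bar v$ and
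$$\bar u_j\bar v+\sum_{e<j}(\bar u_e+\bar u_j)v_e .$$
The matrices $\bar u_j$, $\bar v$, and $\bar u_e+\bar u_j$, $v_e$ for $e<j$, are independent and uniform.

View $u$ as an $sm_1\times s$ matrix and $v$ as an $s\times sm_2$ matrix. The last sum then has Fourier coefficient $2^{-s(j-1)e}$ at any $sm_1\times sm_2$ matrix of rank $e$. There are at most $2^{es(m_1+m_2)}$ matrices of rank $e$. So the density of the sum with respect to the uniform law is at most $\sum_{e\ge0}2^{-se}\le2$. Lemma 4 gives
$$\Delta(G(B,J,W))\le1+(m_1+m_2+2)\big(\Delta(U_1)+\Delta(U_2)\big).$$
Averaging, we get $z(i)\le4z(\lfloor i/2\rfloor)+4z(\lceil i/2\rceil)+1$. Hence $z(i)\le(2i)^3(z(1)+1)$. With (7), this yields
$$z(1)\ge\alpha s^2/(320\lambda^3)-1 .$$

By subadditivity over $B$, we have $2z(1)\le s\,\mathbf E\Delta(G(\{a\},J,\{p\}))$. The last group lies in $N_a\otimes V'$, where $V'$ is spanned by the functions of the $s$ pairs $(p,q)$ with $q\in J$. These pairs are dependent, but each is uniform.

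Let $V$ be an independent pool of size $s$. By submodularity, adding one more uniform pair to $V$ raises the mean gain by at most $\frac1s\mathbf E\Delta(N_a\otimes V)$. Adding all $s$ pairs of $V'$ therefore at most doubles the mean gain. So
$$\mathbf E\Delta(N_a\otimes V)\ge\tfrac12\mathbf E\Delta(N_a\otimes V')\ge z(1)/s\ge5\theta s.\qquad∎$$

### 4.4 Proof of Lemma 6

Relabel time so that the given time is $0$, and let $X$ be the state at that time conditioned to lie in $S$. Take $L=\Lambda^3$ lists of $M=\lfloor\sqrt n\rfloor$ sources each. For every target $b$ and every list $\kappa$, pick a source $j$ uniformly from the list, and let $Z_{b,\kappa}$ add $x_j$ to $x_b$. These $mL$ choices are independent, and the maps commute. Put $Z_b=\prod_\kappa Z_{b,\kappa}$ and $Z=\prod_bZ_b$.

We claim that
$$\mathbf E\,\Delta(g^{-1}Zg;X)\ge mL(\log n)/10.\tag{8}$$

The lemma follows from the claim. Averaged over the roots, each $Z_{b,\kappa}$ is a uniform gate conditioned on $\varphi=x_p$, an event of probability $1/16$. So $\mathbf E\Delta(Z;X_\ell)\le16mL\,h_\ell$, by Proposition 1(b) and (c). Also $H(X_\ell)-H(X_0)\le4\ell\log n$. By (5), (8) and Proposition 1(e),
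$$16mL\,h_\ell+4\ell\log n\ge mL(\log n)/100-1 .$$
Since $mL\ge\lambda\ell$, this gives $h_\ell\ge(\log n)/2000$.

It remains to prove (8). Fix $b$ and $\kappa$, and write $A=A_b$, $\tau=\tau_b$ and $Y=X^A$. When $b$ is free, the conjugate by $g$ of the map that adds $x_i$ to $x_b$ is $T_i=\tau\otimes v_i$. It acts within $A$ for every source $i$, so (6) applies.

Let $Y'$ be obtained from $Y$ by applying the maps $T_i$ chosen from the lists before $\kappa$. Let $j$ be the choice from list $\kappa$. By (6) and the chain rule, it suffices to show that
$$\mathbf E\big(I(j;T_jY');\ b\text{ free}\big)\ge(\log n)/10,\tag{9}$$
where the mutual information is computed with $g$ and the roots fixed.

Let $\mathcal E$ be the event that the conclusions of Lemma 9 hold for both $b$ and $j$. Then $\mathbf P(\mathcal E)=1-o(1)$. In the four steps below we condition on $\mathcal E$. We write $\delta$ and $\delta'$ for the functions defined from the laws of $Y$ and $Y'$.

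*Step 1: many single wires detect $Y$.* Fix $A$. For $a\in A$, let $D_a(y)$ be the mean of $\delta_{N_a\otimes V}(y)$ over a pool $V$ of size $s$ in $A\setminus\{a\}$. Let $E$ be the set of $y$ for which the average of $D_a(y)$ over $a$ is less than $4\theta s$.

Suppose $\mathbf P(Y\in E)\ge1/100$. The state $Y_E$ takes at most $|S|$ values, so $\mathrm{ENT}(Y_E)\ge\alpha nk-nk/\Lambda\ge\alpha nk/2$. By Lemma 10, it fails to be $(W,J)$-generic with probability at most $1000\cdot2^{-s/3}$. Lemma 11 and (2) then give $5\theta s\le4\theta s+7$, which is false.

So $\mathbf P(Y\in E)<1/100$. Since $D_a\le4s$, for $y\notin E$ at least a fraction $\theta/4$ of the wires $a$ have $D_a(y)\ge3\theta s$.

*Step 2: flipping a coin at a leaf.* Given $A$, the wires $a_1,\dots,a_w$ of the leaves of $b$ are uniform distinct elements of $A$, by symmetry. They are independent of $Y$. Since $\theta w\to\infty$, with probability at least $0.99-o(1)$ some $a_i$ has $D_{a_i}(Y)\ge3\theta s$. Take the first such $i$. It does not depend on the coins $z_1,\dots,z_w$.

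Let $D_\tau(y)$ be the mean of $\delta_{\tau\otimes V}(y)$ over a pool $V$ of size $s$ in $A\setminus C(b)$. Flipping $z_i$ changes $\tau$ to $\tau'=\tau N_{a_i}$. The groups $\tau\otimes V$ and $\tau'\otimes V$ commute, and their product contains $N_{a_i}\otimes V$.

Apply Proposition 2(a) and (b), averaged over $V$, to each of the $w$ leaves. With probability $1-o(1)$,
$$D_\tau(Y)+D_{\tau'}(Y)\ge D_{a_i}(Y)-1-2\lambda\ge2\theta s .$$
The term $1$ allows for pools in $A\setminus\{a_i\}$ that meet $C(b)$, an event of probability $O(s\Lambda/n)$. Flipping $z_i$ preserves the distribution. Hence
$$\mathbf P\big(D_\tau(Y)\ge\theta s\big)\ge1/3.\tag{10}$$

*Step 3: the earlier lists do little harm.* All pools in this step lie in $A\setminus C(b)$. The passage from $Y$ to $Y'$ is a uniform choice among at most $n^L$ maps, and these commute with every $\tau\otimes V$. Suppose the event in (10) occurs. By Proposition 2(c), with probability $1-o(1)$ the mean of $\delta'_{\tau\otimes V}(Y')$ over pools of size $s$ is at least
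$$\theta s-L\log n-\lambda\ge\theta s/2 .$$

Split such a pool into $s/s_0$ pools of size $s_0=\lambda^{34}$, and apply Proposition 2(b) repeatedly. The average of the resulting tame variables is tame. So with probability $1-o(1)$, the mean of $\delta'_{\tau\otimes V}(Y')$ over pools of size $s_0$ is at least $\theta s_0/2-\lambda=\lambda^2/2-\lambda$. These values never exceed $4s_0$. Therefore a pool of size $s_0$ has $\delta'_{\tau\otimes V}(Y')\ge2\lambda$ with probability at least $\theta/10$.

A pool of size $w$ contains $\lambda^{33}$ independent pools of size $s_0$, so with probability $1-o(1)$ one of them has this property. By Proposition 2(a), a pool $V$ of size $w$ therefore satisfies
$$\mathbf P\big(\delta'_{\tau\otimes V}(Y')\ge\lambda\big)\ge1/3-o(1).\tag{11}$$

Now condition on the cones of all roots other than $j$. Since $j$ is free, they determine $A$, $\tau$, the law of $Y'$, and the maps $T_i$ for $i\ne j$. By symmetry, the pairs $(p_i,q_i)$ of the leaves of $j$ are uniform disjoint pairs outside these cones. Their law is within $O(w/\Lambda+w^2/n)=o(1)$ in total variation of the law of the pairs in a pool of size $w$. So (11) also holds when $V$ is the span of the functions of these pairs.

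*Step 4: the choice of $j$ can be recovered.* Take this $V$ and put $G=\tau\otimes V$. Fix all of the circuit except the functions at the leaves of $j$. By Lemma 9, $T_j=T^0\eta$, where $T^0$ is fixed and $\eta$ is uniform on $G$.

Let $f'$ be the mass function of $Y'$. Put $\Psi(y)=\sum_{i\ne j}f'(T_iy)$, summed over list $\kappa$. This function does not depend on $\eta$, and its total mass is less than $M$. The set $Q=\{y:\delta'_G(y)\ge\lambda\}$ occupies at most a fraction $2^{-\lambda}$ of each $G$-orbit. By Markov's inequality in $\eta$,
$$\mathbf P\big(Y'\in Q,\ \Psi(T_jY')>f'(Y')\big)\le\sum_{y\in Q}(\Psi\circ T^0)_G(y)\le M2^{-\lambda}=o(1).$$

Given $g$ and the roots, $I(j;T_jY')$ is the mean of
$$\iota=\log\frac{Mf'(Y')}{f'(Y')+\Psi(T_jY')} .$$
By (11) and the last estimate, $\mathcal E$ occurs and $\iota\ge\log M-1$ with probability at least $1/4$. Whenever $b$ is free, $-\iota$ is tame, so the negative part of $\iota$ has mean at most 2. The left side of (9) is therefore at least $(\log M-1)/4-2\ge(\log n)/10$. ∎

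### 4.5 Proof of Lemma 7

Now take $w=\rho^2$ with $\rho=\lambda^9$, and use no sources. Write $D_t=\mathrm{ENT}(X_t)$ and $\beta_t=\beta(X_t)$. We claim that
$$D_t\le\frac{128nk}{\rho}(\beta_t+\beta_{t+\ell})+\frac{32n}{m}(D_t-D_{t+\ell})+(nk)^{-8}.\tag{12}$$

The lemma follows from the claim. By (4), $\beta_t\le C\lambda^5h_t+(nk)^{-15}$. Sum (12) over $T=\lceil nk/\lambda^3\rceil$ consecutive times starting at $t$. Since $D$ is nonnegative and nonincreasing,
$$TD_{t+T}\le C\Big(\frac{nk}{\lambda^4}+\frac{n\ell}m\Big)D_t+T(nk)^{-5}.$$
We have $n\ell/m\le nk/\lambda^4$, so $D_{t+T}\le D_t/2+(nk)^{-5}$. Now iterate $2\lambda$ times.

The bound on the mass function persists in time, so it is enough to prove (12) for $t=0$. Let $Z_b$ be uniform on $R_b$. Then $g^{-1}Z_bg$ is uniform on $R(\tau_b)$. By subadditivity and (3), $\mathbf E\Delta(Z;X_\ell)\le4mk\beta_\ell$. So (5) and (6) give
$$\sum_b\mathbf E\big(\Delta(R(\tau_b);X_0^{A_b});\ b\text{ free}\big)\le D_0-D_\ell+4mk\beta_\ell.\tag{13}$$

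Fix $b$, and write $A=A_b$, $\tau=\tau_b$ and $Y=X_0^A$. Let $\mathcal E$ be the event in Lemma 9 for $b$. We have
$$0\le D_0-\mathrm{ENT}(Y)\le\sum_{a\notin A}\Delta(R_a;X_0).$$
By symmetry, each wire lies outside $A$ with probability at most $m\sqrt\Lambda/n\le1/\rho$. Using (3) and $\mathbf P(\mathcal E)\ge1/2$, we get
$$\mathbf E\big(\mathrm{ENT}(Y);\mathcal E\big)\ge D_0/2-4nk\beta_0/\rho.\tag{14}$$

Condition on $\mathcal E$ and $A$, and let $\delta$ refer to the law of $Y$. For $a\in A$ put
$$\iota_a=\delta_{R_{A\cap[1,a]}}(Y)-\delta_{R_{A\cap[1,a)}}(Y).$$
Then $\iota_a\le k$ and $\sum_a\iota_a\le2\alpha nk$, and the mean of this sum is $\mathrm{ENT}(Y)$. Let $N$ be the number of $a$ with $\iota_a>k/\rho$.

Apply Lemma 3, with $u=k/\rho$, to the group $R_a$ and the state $Y$ with its earlier wires resampled. Restricting and resampling other wires cannot increase the squared Hellinger distance $d(R_a;\cdot)$. Summing over $a$ gives
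$$\mathrm{ENT}(Y)\le4nk\beta_0/\rho+k\,\mathbf EN.\tag{15}$$

For the $i$th leaf of $b$, let $\tau^i=\tau N_{a_i}$. By Proposition 2(a) and (b), the following all hold outside an event of probability at most $(nk)^{-18}$:

- $-20\lambda\le\iota_a\le\delta_{R_a}(Y)+20\lambda$ for every $a\in A$;
- $\delta_{R_{a_i}}(Y)\le\delta_{R(\tau)}(Y)+\delta_{R(\tau^i)}(Y)+40\lambda$ for every $i\le w$.

The first of these implies $N\le3\alpha\rho n\le n/w$. The wires $a_i$ are uniform in $A$. So when $N\le n/w$, one of them has $\iota_{a_i}>k/\rho$ with probability at least $wN/(2n)$. In that case one of $\delta_{R(\tau)}(Y)$ and $\delta_{R(\tau^i)}(Y)$ is at least $k/(3\rho)$.

Flipping $z_i$ exchanges $\tau$ and $\tau^i$ and preserves the distribution. Hence
$$\mathbf P\Big(\delta_{R(\tau)}(Y)\ge\frac k{3\rho}\Big)\ge\frac w{4n}\,\mathbf EN-w(nk)^{-18}.$$
By the lower bound in Lemma 3, the conditional mean of $\Delta(R(\tau);Y)$ is at least $\frac{\rho k}{16n}\mathbf EN-(nk)^{-10}$. Combining this with (14) and (15), each term on the left of (13) is at least
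$$\frac{\rho D_0}{32n}-\frac{k\beta_0}2-(nk)^{-10}.$$
There are $m$ terms, and (12) follows. ∎

**Remark.** Theorem 8 does not determine the order of $T_{\rm mix}$ when $k$ is below a power of $\log n$ or above $2^{n^c}$. It also leaves open the leading constant and the question of cutoff.
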